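# The minimax risk of k-means clustering in high dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the excess risk of $k$-means clustering from $n$ observations in the unit ball of a Hilbert space. The best lower bound, of order $\sqrt{k/n}$, dates from 1998, and the best upper bound is of order $\sqrt{k\log k/n}$. We show that $\sqrt{k/n}$ is not the minimax rate. For all large $k$ and all $n$, every estimator has worst-case excess risk at least a constant times $\min\{1,\sqrt{k\log k/(n\log\log k)}\}$. This determines the rate up to a factor $\sqrt{\log\log k}$. For the uniform deviation of the empirical risk, the same lower bound holds without the iterated logarithm. The additional factor is a selection cost, of the kind known from sparse additive regression.

**Keywords.** Algebraic geometry codes, fat-shattering dimension, $k$-means, minimax risk, vector quantization.

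## 1. Introduction

The $k$-means method summarizes a distribution $P$ by centers $\mathbf c=(c_1,\dots,c_k)$ that make

$$R_P(\mathbf c)=\int\min_{j\le k}\|x-c_j\|^2\,P(dx) \tag{1.1}$$

small. In practice the centers are fitted to a sample. The data often have very high dimension, or infinite dimension as in kernel methods, so one wants guarantees that depend only on $k$ and the sample size $n$.

Bartlett, Linder and Lugosi [6] showed that no estimator can guarantee excess risk of smaller order than $\sqrt{k/n}$. Upper bounds have since come down from $k/\sqrt n$ [7] to $\sqrt{k\log k/n}$ [8]. Whether the rate $\sqrt{k/n}$ can be attained has remained open. We show that it cannot, and that the exponent of the logarithm in [8] is correct.

Our starting point is an idea of Yang and Tokdar [19]. They showed that the minimax risk for a sum of $k$ sparse regression functions has two parts. One adds up the costs of estimating the components. The other pays, for each component, the logarithm of the number of candidates from which it is selected. Their lower bound places components in orthogonal subspaces and combines them at random. We regard each center as a component and ask whether clustering has a selection cost too. The construction in [6] cannot reveal one, since it offers a bounded number of alternatives per center.

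The difficulty is that candidates cannot be prescribed. An optimal center is the mean of its cluster, and that cluster competes with every other subset of the support. Many overlapping clusters tend to create larger clusters that are just as tight, and then there is nothing to select. We use error-correcting codes to build a point set in which every point of the relevant part lies in very many exactly tied clusters, while every competing clustering is provably no better.

Section 2 fixes notation. Section 3 reviews earlier bounds and states the minimax result, and Section 4 treats uniform deviations. The main proofs are in Section 5. They rest on the coding and packing lemmas of Section 6.

## 2. Notation

Let $\mathbb B$ be the closed unit ball of $\ell_2$. A *codebook* is a $k$-tuple $\mathbf c$ of points, and its loss is $\ell_{\mathbf c}(x)=\min_j\|x-c_j\|^2$. Projecting centers onto $\mathbb B$ does not increase the loss on $\mathbb B$, so we take $\mathbf c\in\mathbb B^k$. Let $P_n$ be the empirical law of $n$ independent draws from $P$. Define

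$$r_n(k)=\inf_{\hat{\mathbf c}}\sup_P\Big\{E\,R_P(\hat{\mathbf c})-\inf_{\mathbf c}R_P(\mathbf c)\Big\},\qquad
\Delta_n(k)=\sup_P E\sup_{\mathbf c}|R_{P_n}(\mathbf c)-R_P(\mathbf c)|.$$

Here $P$ ranges over distributions on $\mathbb B$, and $\hat{\mathbf c}$ over all estimators, possibly randomized.

The letters $c$ and $C$, and the constants implied by $\asymp$, are positive and absolute. Vectors $e_\bullet$ with distinct subscripts are orthonormal.

Throughout, $q=256$. An integer $N$ is *admissible* if $N=15\cdot16^i$ for some $i\ge1$. For a vector or matrix over $\mathbb F_q$ with $N$ rows, $z(\cdot)$ denotes the fraction of rows that are zero.

A hypergraph is *linear* if two distinct edges share at most one vertex. A *matching* is a family of disjoint edges.

## 3. Minimax risks for clustering with many centers

### 3.1. Overview of known results

Consistency of empirical $k$-means goes back to Pollard [16]. For the unit ball of $\mathbb R^d$, the lower bound of [6] has order $\sqrt{k^{1-4/d}/n}$; see also [2]. Letting $d$ grow gives order $\sqrt{k/n}$. To our knowledge, its dependence on $k$ has not been improved since.

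Biau, Devroye and Lugosi [7] proved the dimension-free upper bound $Ck/\sqrt n$. Fefferman, Mitter and Narayanan [12] obtained $\sqrt{k/n}$ up to logarithmic factors. Appert and Catoni [3] reduced these factors to $\sqrt{\log k}\,\log(n/k)$. Finally, Cohen-Addad, Lattanzi and Schwiegelshohn [8] proved, for $k\ge2$,

$$r_n(k)\le C\sqrt{k\log k/n}. \tag{3.1}$$

A factor $\log k$ is known to occur in the Vapnik–Chervonenkis (VC) dimension of $k$-fold unions [11, 9]. Those constructions provide no fixed margin, which a squared-distance loss requires. They also do not make the selected sets optimal clusters.

### 3.2. A new lower bound

**Theorem 3.1.** *There are absolute constants $c>0$ and $k_0$ such that, for all $k\ge k_0$ and $n\ge1$,*

$$r_n(k)\ \ge\ c\,\min\left\{1,\ \sqrt{\frac{k\log k}{n\log\log k}}\right\}.$$

**Remark 3.2.** Together with (3.1), the theorem shows that for small $\varepsilon$ the sample size needed for excess risk $\varepsilon$ lies between

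$$\frac{c\,k\log k}{\varepsilon^2\log\log k}\qquad\text{and}\qquad\frac{C\,k\log k}{\varepsilon^2}.$$

In particular, no bound $r_n(k)\le C\sqrt{k(\log k)^a/n}$ holds with $a<1$. We do not determine whether the factor $\log\log k$ belongs in the true rate.

**Remark 3.3.** The distributions in the proof have at most $Ck\log k$ atoms. The bound therefore holds in $\mathbb R^d$ once $d\ge Ck\log k$. We make no claim for fixed $d$, and we have not tried to optimize the constants.

**Remark 3.4.** The competing clusters have $t$ points each, and there are at least $e^{4t}$ candidates through a point. Selection then costs order $t$ per center. Our configuration needs $\log k\asymp t\log t$, which is the source of the iterated logarithm.

## 4. Uniform deviations of the empirical risk

The usual way to bound the excess risk of empirical $k$-means is through $r_n(k)\le2\Delta_n(k)$. The next theorem shows that this route cannot improve (3.1) at all.

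**Theorem 4.1.** *For all large $k$ there is a set $\Xi$ of at least $ck\log k$ unit vectors with the following property. For every $A\subset\Xi$, some codebook satisfies $\ell_{\mathbf c}=1-q^{-1}\mathbf 1_A$ on $\Xi$. Consequently, for all $n\ge1$,*

$$\Delta_n(k)\ \ge\ c\min\big\{1,\sqrt{k\log k/n}\big\}.$$

**Remark 4.2.** The proof also shows that $\max_j\langle x,c_j\rangle$ equals $1/q$ on $A$ and is at most $2/(5q)$ on $\Xi\setminus A$. Take $m$ orthogonal copies of $\Xi$, add the $j$th centers across the copies, and divide by $\sqrt m$. This shatters $m|\Xi|$ points at scale $0.3/(q\sqrt m)$.

Hence, for $\varepsilon\le10^{-3}$ and large $k$, the class $\{x\mapsto\max_j\langle x,c_j\rangle:\mathbf c\in\mathbb B^k\}$ has fat-shattering dimension at least $ck\log k/\varepsilon^2$ at scale $\varepsilon$. This matches the dimension-free upper bound of Attias and Kontorovich [5].

## 5. Proofs of the main results

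### 5.1. Minimax risk

**The code.** Lemma 6.2 provides constants $\Gamma=10^{-3}$ and $L\ge q$ and, for each large admissible $N$, a linear code $\mathcal C\subset\mathbb F_q^N$ with three properties.

- **(C1)** $z(u)\le1/2$ for every nonzero $u\in\mathcal C$.
- **(C2)** At least $2^{N/6}$ one-dimensional subspaces of $\mathcal C$ are spanned by words with $z(u)=1/2$.
- **(C3)** There are no $L$ distinct words whose pairwise differences all satisfy $z>1/2-\Gamma$.

Given a large $k$, let $N$ be the largest admissible integer with $N^N\le k/2$. Let $t=q^h$ be the largest power of $q$ not exceeding $N/40$. Then

$$t\asymp N\asymp\log k/\log\log k. \tag{5.1}$$

Let $\mathcal M$ be the space of $N\times h$ matrices with all columns in $\mathcal C$. Its size satisfies $|\mathcal M|\le t^N\le k/2$.

A *flat* is a set $\{M+uw^\top:w\in\mathbb F_q^h\}$ with $M\in\mathcal M$ and $0\ne u\in\mathcal C$. It is *minimal* if $z(u)=1/2$. A flat has $t$ elements, and any two of them determine it. By (C2), the minimal flats form a regular linear hypergraph on $\mathcal M$ of degree at least $2^{N/6}\ge e^{4t}$.

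**The point set.** Put

$$\alpha=\frac1{96},\qquad \eta=\frac1{4L^2},\qquad \gamma=\frac{\Gamma\eta}4,\qquad \beta=\frac12-\gamma,\qquad T=\Big\lceil\frac{2kt}{\alpha|\mathcal M|}\Big\rceil\ge t.$$

For $M\in\mathcal M$, with rows $M_1,\dots,M_N$, and for $1\le i\le2T$, define

$$x_{M,i}=\sqrt\beta\,e_M+\begin{cases}N^{-1/2}\sum_{\nu=1}^N e_{i,\nu,M_\nu},& i\le T,\\[2pt] e_{i,M},& i>T.\end{cases}$$

Let $U$ be the set of these points. Each has squared norm $1+\beta<2$, and

$$4kt/\alpha\le|U|\le5kt/\alpha. \tag{5.2}$$

We work in the ball of radius $\sqrt2$, where losses are at most $8$. Rescaling changes the minimax risk by a factor $2$.

Points with the same $i$ form a *layer*. The layer is *lower* if $i\le T$ and *upper* otherwise. Points with the same $M$ form a *cell*. Each lower layer carries a copy of every flat. A *block* is a cell or one of these copies. Two distinct blocks share at most one point.

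Call two distinct points *close* if they lie in the same lower layer and their matrices satisfy $z(M-M')>1/2-\Gamma$. Call them *far* if they are neither close nor in the same cell.

Within a lower layer, distinct points have inner product $z(M-M')\le1/2$. Within a cell they have inner product $\beta$. All other pairs are orthogonal. Thus $W(x,y)=\langle x,y\rangle-\beta$ satisfies

$$W\le\gamma\ \text{ on close pairs},\qquad W=0\ \text{ within a cell},\qquad W\le-\Gamma/2\ \text{ on far pairs}. \tag{5.3}$$

We need two facts about blocks.

- **(B1)** Any $L$ points containing no far pair lie in one block.
- **(B2)** A point outside a block is far from all but at most $q$ points of that block.

For (B1), suppose two of the points share a cell. They lie in different layers, so no point outside the cell is close to both. All the points therefore lie in that cell. If no two share a cell, all pairs are close, and Lemma 6.3(b) applies.

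For (B2), the case of a flat and a point in the same layer is Lemma 6.3(c). In every other case there is at most one exception.

Let $k'=k-|\mathcal M|\ge k/2$. A *standard partition* of $U$ consists of $k'$ disjoint minimal flats in the lower layers, together with what remains of each cell. It has exactly $k$ parts.

**Lemma 5.1.** *For large $k$, the centroids of every standard partition form an optimal codebook for the uniform distribution on $U$.*

*Proof.* For a nonempty $S\subset U$, let $s=|S|$, let $a(S)$ count its points in upper layers, and put

$$v(S)=\frac1s\sum_{x\ne y\in S}W(x,y).$$

The sum runs over ordered pairs. Expanding squares about the centroid $\bar x_S$ gives

$$\sum_{x\in S}\|x-\bar x_S\|^2=s-1-v(S). \tag{5.4}$$

Let $\lambda=\gamma(t-1)$, so that $\lambda/T\le\gamma$. We claim that

$$v(S)+\lambda\,a(S)/T\le\lambda. \tag{5.5}$$

Let $F$ be the number of ordered far pairs in $S$. By (5.3), the left side of (5.5) is at most $2\gamma s-\Gamma F/(2s)$. This proves the claim if $F\ge\eta s^2$. It also proves it if $s\le4L^2$, since $t$ is large.

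Now suppose $F<\eta s^2$ and $s>4L^2$. Draw $L$ independent uniform points from $S$. With probability at least

$$1-\binom L2(\eta+1/s)\ge3/4,$$

they are distinct and contain no far pair. By (B1) they then lie in one block. Fix values of the first two draws for which the conditional probability of this event is at least $3/4$. These two points lie in a unique block $Q$. Considering the third draw gives $|S\cap Q|\ge3s/4$.

Let $b=|S\setminus Q|$. At most $2bs$ ordered pairs involve a point outside $Q$. By (B2), at least $2b(3s/4-q)\ge bs$ of them are far. These pairs, together with the upper-layer points outside $Q$, contribute at most

$$2\gamma b-\Gamma b/2+\gamma b\le0$$

to the left side of (5.5).

It remains to consider $S\cap Q$. If $Q$ is a flat, it has no upper-layer points, and its pairs contribute at most $\gamma(t-1)=\lambda$. If $Q$ is a cell, its pairs contribute zero, and it has only $T$ upper-layer points. This proves (5.5).

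Any codebook partitions $U$ into $j\le k$ nonempty Voronoi clusters, with ties broken arbitrarily. Its total loss is at least that of the centroids of these clusters. There are $T|\mathcal M|$ upper-layer points in all. Summing (5.4) and (5.5) therefore bounds the total loss below by

$$|U|-j(1+\lambda)+\lambda|\mathcal M|\ \ge\ |U|-k-\lambda k'.$$

A minimal flat has $v=\lambda$, and a subset of a cell has $v=0$. So every standard partition attains this bound. ∎

*Proof of Theorem 3.1.* Write $R_0$ for the risk under the uniform distribution on $U$, and $R_0^*$ for its minimum. Pair each lower-layer point $y=x_{M,i}$ with $y^*=x_{M,i+T}$. Let $\sigma=(\sigma_y)$ be independent uniform signs. For $0<\delta\le1/2$, set

$$P_\sigma\{y\}=\frac{1+\delta\sigma_y}{|U|},\qquad P_\sigma\{y^*\}=\frac{1-\delta\sigma_y}{|U|}.$$

The corresponding risk is

$$R_\sigma(\mathbf c)=R_0(\mathbf c)+\frac\delta{|U|}\sum_y\sigma_y\{\ell_{\mathbf c}(y)-\ell_{\mathbf c}(y^*)\}. \tag{5.6}$$

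*The optimum.* Let $\mathbf c$ be the codebook of a standard partition, and let $A$ be the union of its flats. The lower bound in the proof of Lemma 5.1 is attained by this partition, so each point's own centroid is a nearest center.

The loss is therefore $(1-\gamma)(1-1/t)$ on $A$. On the remainder of a cell, of size $s\ge T\ge t$, it is $1-1/s$. Hence $\ell_{\mathbf c}(y)-\ell_{\mathbf c}(y^*)$ vanishes for $y\notin A$ and is within $1/t$ of $-\gamma$ for $y\in A$. Since $|A|=k't$,

$$R_\sigma(\mathbf c)\le R_0^*-\frac\delta{|U|}\Big(\gamma\sum_{y\in A}\sigma_y-k'\Big). \tag{5.7}$$

We now choose $A$ using $\sigma$. Let $Z$ be the largest number of disjoint minimal flats on which all signs are positive, and let $\mu=T|\mathcal M|/t$. Then $Z\le\mu$.

By (5.1), $|\mathcal M|\le\exp(e^t)$ for large $k$. Lemma 6.4, applied in each lower layer, gives $EZ\ge\alpha\mu$. Thus $Z\ge\alpha\mu/2\ge k$ with probability at least $\alpha/2$.

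On this event, use $k'$ disjoint positive flats. Otherwise use a fixed family of $k'$ parallel minimal flats. The sum of the signs over the fixed family has expected absolute value at most $\sqrt{k't}$, so

$$E\sum_{y\in A}\sigma_y\ge\frac\alpha2k't-\sqrt{k't}.$$

Combining this with (5.2) and (5.7), for large $k$ we get

$$E\inf_{\mathbf c}R_\sigma(\mathbf c)\le R_0^*-\theta\delta,\qquad\theta=\gamma\alpha^2/80. \tag{5.8}$$

*An arbitrary estimator.* We use Assouad's argument, as in [6]. Changing one sign gives Kullback–Leibler divergence

$$\frac{2\delta}{|U|}\log\frac{1+\delta}{1-\delta}\le\frac{6\delta^2}{|U|}$$

per observation. The quantity $E|E(\sigma_y\mid\text{data})|$ is the total variation distance between the laws of the data given $\sigma_y=1$ and given $\sigma_y=-1$. By convexity and Pinsker's inequality, it is at most $\delta\sqrt{3n/|U|}$.

In (5.6), use $R_0(\hat{\mathbf c})\ge R_0^*$ and condition on the data. There are $|U|/2$ terms and losses lie in $[0,8]$, so

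$$E\,R_\sigma(\hat{\mathbf c})\ge R_0^*-4\delta^2\sqrt{3n/|U|}. \tag{5.9}$$

Take $\delta=(\theta/14)\min\{1,\sqrt{|U|/n}\}$. By (5.8) and (5.9), the excess risk averaged over $\sigma$ is at least $\theta\delta/2$. The theorem follows from (5.1) and (5.2). ∎

### 5.2. Uniform deviations

Here the codebooks need not be optimal. We can therefore use point–line incidences, which give a smaller configuration. Incidences underlie the VC lower bounds of [11]. We obtain a fixed margin by taking coordinates in a function field, using the fact that products of low-degree functions still have few zeros.

*Proof of Theorem 4.1.* Let $N$ be the largest admissible integer with $2^{4N}\le k-1$, and put $t=\lfloor N/6\rfloor\asymp\log k$.

Use the function field and the places $\mathfrak p_1,\dots,\mathfrak p_N$ of Fact 6.1. Choose a divisor $E$ of degree $N/5$ whose support avoids these places. Put $\mathcal A=\mathcal L(E)$ and $\mathcal D=\mathcal L(2E)$. Then

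$$|\mathcal A|\ge q^{2N/15}\ge e^{4t},\qquad|\mathcal D|\le2^{4N}.$$

A nonzero element of $\mathcal D$ vanishes at no more than $2N/5$ of the places. Write $f_\nu=f(\mathfrak p_\nu)$.

Fix $\mathcal A_0\subset\mathcal A$ of size $t$, and let $V=\mathcal A_0\times\mathcal D$. For $(a,b)\in\mathcal A\times\mathcal D$, define the *line* $\{(u,au+b):u\in\mathcal A_0\}\subset V$. Since the coordinates lie in a field, the lines form a linear $t$-uniform hypergraph, regular of degree $|\mathcal A|$. Also $|V|\le\exp(e^t)$ for large $k$.

Represent points and lines by

$$\phi(u,p)=\frac1{\sqrt N}\sum_\nu e_{\nu,u_\nu,p_\nu},\qquad
\psi(a,b)=\frac1{q\sqrt N}\sum_\nu\sum_{y\in\mathbb F_q}e_{\nu,\,y,\,a_\nu y+b_\nu}.$$

Then $\|\phi\|=1$ and $\|\psi\|^2=1/q$. Moreover, $q\langle\phi,\psi\rangle$ is the fraction of places at which $p-au-b\in\mathcal D$ vanishes. This fraction is $1$ if the point is on the line and at most $2/5$ otherwise. Consequently $\|\phi-\psi\|^2=1-1/q$ on the line, and $\|\phi-\psi\|^2>1$ off it.

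Take $\lfloor(k-1)/|\mathcal D|\rfloor$ orthogonal copies of this configuration. They contain $m\asymp k\log k$ points in all. Let $\mathcal F$ be the family of unions of disjoint lines. Each $A\in\mathcal F$ uses at most $m/t\le k-1$ lines. The vectors $\psi$ of these lines, with the remaining centers at the origin, give loss $1-q^{-1}\mathbf 1_A$.

For independent uniform signs $\sigma_x$, Lemma 6.4 gives

$$E\max_{A\in\mathcal F}\sum_{x\in A}\sigma_x\ge\alpha m.$$

The standard chaining bound for VC classes [10, Chapters 3–4] bounds the left side by $C\sqrt{m\,\mathrm{VC}(\mathcal F)}$. So $\mathcal F$ shatters a set $\Xi$ of size at least $cm$, which proves the first assertion.

For $P$ uniform on $\Xi$, the supremum defining $\Delta_n(k)$ is at least $q^{-1}\mathrm{TV}(P_n,P)$. The mean absolute deviation of a binomial variable gives $E\,\mathrm{TV}(P_n,P)\ge c\min\{1,\sqrt{|\Xi|/n}\}$. ∎

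## 6. Auxiliary results

We first record the algebraic facts used. The first assertion is due to Garcia and Stichtenoth [13]. The others are standard [18].

**Fact 6.1.** *For every admissible $N$ there is a function field with full constant field $\mathbb F_{256}$, genus $g\le N/15$, and distinct rational places $\mathfrak p_1,\dots,\mathfrak p_N$. It has the following properties.*

1. *There are at most $(1+\sqrt q)^{2g}$ divisor classes of each degree.*
2. *Every class has a representative whose support avoids $\mathfrak p_1,\dots,\mathfrak p_N$.*
3. *If $\deg G\ge0$, the Riemann–Roch space satisfies $\deg G+1-g\le\dim\mathcal L(G)\le\deg G+1$.*
4. *If the support of $G$ avoids these places, a nonzero $f\in\mathcal L(G)$ vanishes at no more than $\deg G$ of them.*

The first step of the next proof is the argument of Ashikhmin, Barg and Vlăduţ [4] for codes with exponentially many words of minimum weight. The other steps combine the Johnson bound with the linear independence argument familiar from list decoding of random linear codes.

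**Lemma 6.2.** *Let $\Gamma=10^{-3}$ and $L=q^{100000}$. For every sufficiently large admissible $N$, some linear code $\mathcal C\subset\mathbb F_q^N$ satisfies (C1)–(C3).*

*Proof.* *Step 1: many words with $z=1/2$.* Consider the $\binom N{N/2}$ divisors $\sum_{\nu\in S}\mathfrak p_\nu$ with $|S|=N/2$. They fall into at most $17^{2N/15}\le2^{0.55N}$ classes. For large $N$, one class contains at least $2^{2N/5}$ of them.

Let $G$ represent that class and avoid the places. Let $\mathcal C_0$ be the code obtained by evaluating $\mathcal L(G)$ at $\mathfrak p_1,\dots,\mathfrak p_N$. It satisfies (C1). Each $S$ in the class gives a function with divisor $\sum_{\nu\in S}\mathfrak p_\nu-G$, and hence a word with zero set exactly $S$. So $\mathcal C_0$ has at least $2^{2N/5}$ pairwise nonproportional words with $z=1/2$.

*Step 2: few common neighbors.* Call distinct words *adjacent* if their difference has $z>1/2-\Gamma$. We show that any $1000$ distinct words of $\mathcal C_0$ have at most $2^{14}q^{N/80}$ common neighbors.

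Put $\varphi(u)=N^{-1/2}\sum_\nu e_{\nu,u_\nu}$. Then $\langle\varphi(u),\varphi(u')\rangle=z(u-u')$, so distinct words have images at squared distance at least $1$. Let $\bar\varphi$ be the mean of the $1000$ images. We have $\|\bar\varphi\|^2\le1/2+1/2000$, so every common neighbor $u$ satisfies

$$\|\varphi(u)-\bar\varphi\|^2\le1-2(1/2-\Gamma)+1/2+1/2000=0.5025.$$

Split the $N$ positions into $80$ equal groups. For each common neighbor, choose a group carrying at least $1/80$ of this squared norm. Deleting the coordinates of that group from $\varphi(u)-\bar\varphi$ leaves a vector of squared norm at most $0.497$.

Consider $s$ common neighbors that have the same chosen group and the same symbols on it. Their shortened vectors are still at squared distance at least $1$, so their inner products are at most $-0.003$. The squared norm of their sum is nonnegative, which gives

$$0.497s-0.003s(s-1)\ge0,\qquad\text{hence } s\le167.$$

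There are $80q^{N/80}$ choices of a group and its symbols. This proves the bound.

*Step 3: a random subcode.* Let $\mathcal C$ be the kernel of a uniformly random linear map $\mathcal C_0\to\mathbb F_q^{N/40}$. It inherits (C1).

Each word from Step 1 survives with probability $2^{-N/5}$, and these events are pairwise independent. By Chebyshev's inequality, (C2) holds with probability tending to one.

Put $j=100000$. By Step 2, $\mathcal C_0$ has at most $q^{1000N}(2^{14}q^{N/80})^j$ pairwise adjacent $j$-tuples. A linearly independent tuple survives with probability $q^{-jN/40}$. The expected number of surviving independent, pairwise adjacent tuples is therefore at most $2^{14j}q^{-250N}$, which tends to zero.

Any $q^j$ distinct words include $j$ linearly independent ones. So (C3) also holds with probability tending to one. ∎

The next lemma concerns the matrix space $\mathcal M$ of Section 5.1, which is an interleaved code. Sorting its words by rank is a device from [15].

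**Lemma 6.3.**

*(a) Every nonzero $B\in\mathcal M$ has $z(B)\le1/2$. If $z(B)>1/2-\Gamma$, then $B$ has rank one.*

*(b) If all pairwise differences of $L$ distinct matrices in $\mathcal M$ have $z>1/2-\Gamma$, then the matrices lie in one flat.*

*(c) If $M'$ lies outside a flat, then $z(M'-M'')>1/2-\Gamma$ for at most $q$ members $M''$ of that flat.*

*Proof.* (a) The first assertion follows from (C1). Suppose $B$ has two independent columns. Their span has $q+1$ one-dimensional subspaces, each with support of size at least $N/2$. Every position in the support of the span belongs to exactly $q$ of these supports. The span thus has support of size at least $(q+1)N/(2q)$, and

$$z(B)\le1/2-1/(2q)\le1/2-\Gamma.$$

(b) Translate so that one matrix is zero. By (a), the others have rank one, and so do their differences. Two rank-one matrices whose difference has rank one share their column space or their row space.

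If all the column spaces agree, the matrices lie in a flat. Otherwise two of the matrices have different column spaces, and hence a common row space spanned by some $w$. Every other nonzero matrix differs in column space from at least one of these two, so it has the same row space. All $L$ matrices are then of the form $uw^\top$ with $u\in\mathcal C$. Since $z(uw^\top-u'w^\top)=z(u-u')$, this contradicts (C3).

(c) Write the flat as $\{M+uw^\top\}$ and put $B=M'-M$. Some column of $B$ is not a multiple of $u$. So there is a vector $\xi$ with $\xi^\top u=0$ and $w_0^\top:=\xi^\top B\ne0$.

For every $w$, the row space of $B-uw^\top$ contains $w_0$. If this matrix has rank one, $w_0$ spans its row space. Any two such $w$ therefore differ by a multiple of $w_0$, so there are at most $q$ of them. Now apply (a). ∎

The last lemma uses Rödl's nibble [17]; see [1] for linear hypergraphs. We give a proof because our edge size grows like the logarithm of the degree.

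We use the tail bound of Gavinsky, Lovett, Saks and Srinivasan [14]. Suppose $I_1,\dots,I_d$ are indicator functions of independent random variables, and each variable affects at most $t$ of the indicators. Then

$$P\Big\{\Big|\sum_j(I_j-EI_j)\Big|\ge\tau d\Big\}\le2e^{-2\tau^2d/t}. \tag{6.1}$$

**Lemma 6.4.** *Let $t$ be sufficiently large. Consider a linear $t$-uniform hypergraph on a set $V$ with $|V|\le\exp(e^t)$, regular of degree $D\ge e^{4t}$. Retain each vertex independently with probability $1/2$. Then the largest matching on the retained vertices has expected size at least $|V|/(96t)$.*

*Proof.* Let $V_0$ be the retained set. Put $\pi=1-1/t$ and define

$$D_0=2^{1-t}D,\qquad p_i=\frac1{4tD_i},\qquad D_{i+1}=D_i\Big(\frac\pi{1-p_i}\Big)^{t-1}.$$

Since $\pi^{t-1}\ge1/e$, we have $D_i\ge2e^{2t}$ for $0\le i\le t$.

We construct sets $V_0\supset V_1\supset\cdots$. Let $d_i(v)$ be the degree of $v$ in the hypergraph induced on $V_i$. We continue as long as

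$$(1-t^{-2})^{i+1}D_i\le d_i(v)\le(1+t^{-2})^{i+1}D_i\qquad\text{for all }v\in V_i. \tag{6.2}$$

For $i<t$, this places all degrees in $[D_i/2,2D_i]$.

In round $i=0,\dots,t-1$, mark each edge inside $V_i$ independently with probability $p_i$. Add to the matching every marked edge that meets no other marked edge. Then delete all vertices of marked edges.

A given vertex escapes this deletion with probability at least $1-2D_ip_i\ge\pi$. Use a further independent coin at each vertex, deleting it with the probability that makes its overall survival probability exactly $\pi$. The survivors form $V_{i+1}$. The selected edges are disjoint, both within and across rounds.

*The condition (6.2) rarely fails.* Given $v\in V_0$, linearity shows that $d_0(v)$ is binomial with parameters $D$ and $2^{1-t}$. Chernoff's bound gives failure probability at most $2\exp\{-D_0/(3t^4)\}$ at $v$.

Now condition on the history up to round $i$, with (6.2) holding, and fix $v\in V_i$. For each remaining edge $f\ni v$, let $I_f$ indicate that no vertex of $f\setminus\{v\}$ is deleted by its own coin or by a marked edge other than $f$. If $v$ survives, then $d_{i+1}(v)=\sum_fI_f$.

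Two vertices of $f$ share no other edge. Hence

$$EI_f=\{\pi/(1-p_i)\}^{t-1}=D_{i+1}/D_i\ge1/e.$$

The marks of edges through $v$ affect none of the $I_f$. Any other edge meets at most $t$ edges through $v$, and each vertex coin affects at most one $I_f$.

Apply (6.1) with $\tau=t^{-2}/e$ and $d=d_i(v)\ge e^{2t}$. The probability that $v$ survives and violates (6.2) at stage $i+1$ is at most $2\exp(-2e^{2t-2}/t^5)$. A union bound over at most $\exp(e^t)$ vertices and $t$ stages shows that (6.2) ever fails with probability at most $1/100$, for large $t$.

*The size of the matching.* Let $G_i$ be the event that (6.2) holds through stage $i$. For $i<t$,

$$E\big(|V_i|\mathbf 1_{G_i}\big)\ge\pi^i|V|/2-|V|/100\ge|V|/6.$$

On $G_i$ there are at least $|V_i|D_i/(2t)$ remaining edges. Each meets at most $2tD_i$ others, so it joins the matching with probability at least $p_i(1-2tD_ip_i)=p_i/2$.

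Round $i$ therefore contributes at least $E(|V_i|\mathbf 1_{G_i})/(16t^2)\ge|V|/(96t^2)$ edges in expectation. Summing over the $t$ rounds completes the proof. ∎
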